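\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\haus}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1. #2.}\par\nopagebreak\smallskip}

\title[The missing link at $p=2$]{The missing link at $p=2$\\ -- Invertible Minimizers of the Neohookean Energy}
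\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the incompressible Neohookean energy in three dimensions attains its minimum in a class of deformations that all satisfy the $(INV)$ condition. The class is defined without reference to approximating sequences. It consists of a.e.\ injective $W^{1,2}$ mappings that preserve the linking number of almost every pair of loops. The result extends to compressible energies whose volumetric term grows at least like $t^{-2}$ at zero, to the M\"uller--Spector model of cavitation and to nematic elastomers.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the existence of energy minimizers in the simplest model of rubber. Let $\Omega\subseteq\R^3$ be a bounded Lipschitz domain and let $b$ be a sense-preserving bi-Lipschitz homeomorphism of $\R^3$. By a \emph{deformation} we mean a mapping $u\in W^{1,2}_{\loc}(\R^3,\R^3)$ with $u=b$ outside $\Omega$. Its Neohookean energy is
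\begin{equation}\label{energy}
E(u):=\int_\Omega\bigl(|Du|^2+H(J_u)\bigr)\,dx,
\end{equation}
where $J_u=\det Du$ and $H\colon\R\to[0,\infty]$ is a convex lower semicontinuous function with
\begin{equation}\label{H1}
H=\infty\text{ on }(-\infty,0]\qquad\text{and}\qquad\lim_{t\to\infty}\frac{H(t)}{t}=\infty .
\end{equation}
The classical incompressible material corresponds to $H(1)=0$ and $H=\infty$ elsewhere. The problem is to find a class of deformations which excludes interpenetration of matter and on which $E$ attains its minimum.

The theory of Ball \cite{Ball} does not apply, since $E$ bounds $\cof Du$ only in $L^1$. In fact $E$ is in general not weakly lower semicontinuous on $W^{1,2}$, see \cite{BM}. For energies with $|Du|^p$, $p>2$, the problem was solved by M\"uller and Spector \cite{MS}. Their $(INV)$ condition asks that the image of a sphere encloses the material inside the sphere and no other material. Cavities are then either forbidden or charged for their surface. Conti and De Lellis \cite{CDL} defined $(INV)$ for $p=2$, but they also showed that it can be lost under weak convergence. It has since been an open problem to find a replacement for the M\"uller--Spector class at this exponent. We refer to Barchiesi, Henao, Mora-Corral and Rodiac \cite{BHMCR2} for a recent account, and to \cite{BHMCR} for a relaxed problem whose admissible mappings may violate $(INV)$.

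The closest positive results work with weak limits of homeomorphisms. Dole\v{z}alov\'a, Hencl and Mal\'y \cite{DHM} proved that such a limit satisfies $(INV)$ if $\int(|Du_k|^2+J_{u_k}^{-2})$ is bounded along the sequence. Minimizers in the weak closure of homeomorphisms were obtained in \cite{DHMo} and \cite{K}, and Kalayanamit \cite{K} showed that they have a Sobolev inverse if they satisfy $(INV)$. Campbell, Dole\v{z}alov\'a and Hencl \cite{CDH} reached every $p>1$ and included cavities, without obtaining $(INV)$. In all these results a mapping is admissible if a suitable approximating sequence exists. For $p=2$ we know of no way to decide this from the mapping itself.

Our starting point is the idea of \cite{CDH}, which has two parts. The first is that weak convergence controls curves even when it does not control spheres, so injectivity should be derived from the linking number (this goes back to \cite{HM}, \cite{HO} and \cite{BHZ}). The second is that, once the limit is injective, the limit of the Jacobians can be identified by measuring images, with no integration by parts. We keep the second part and turn the first into a definition.

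\begin{definition}\label{deflink}
Let $p\ge1$. A mapping $u\in W^{1,p}_{\loc}(\R^3,\R^3)$ \emph{preserves links} if there is a locally integrable Borel function $g\colon\R^3\to[0,\infty]$ with the following property. Whenever $\gamma_1,\gamma_2$ are disjoint rectifiable loops with $\int_{\gamma_1}g+\int_{\gamma_2}g<\infty$, the loops $u\circ\gamma_1$ and $u\circ\gamma_2$ either intersect or satisfy
$$
\lk(u\circ\gamma_1,u\circ\gamma_2)=\lk(\gamma_1,\gamma_2).
$$
\end{definition}

The meaning of $u\circ\gamma$ is recalled in the Preliminaries. A related property, concerning the signs of a special family of links, was used by Kalayanamit and Henao \cite{KH}. We set
$$
\begin{aligned}
\cL&:=\bigl\{u\text{ a deformation}:\ E(u)<\infty,\ u\text{ is injective a.e.\ and preserves links}\bigr\},\\
\cL_0&:=\Bigl\{u\in\cL:\ \int_\Omega J_u\,dx=|b(\Omega)|\Bigr\}.
\end{aligned}
$$
The class $\cL$ contains all homeomorphisms of finite energy, including those that open finitely many cavities. The class $\cL_0$ consists of the members of $\cL$ that leave no void in $b(\Omega)$. We assume from now on that
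\begin{equation}\label{H2}
\liminf_{t\to0^+}t^2H(t)>0,
\end{equation}
which holds in particular for the incompressible material.

\begin{thm}\label{main}
Let $H$ satisfy \eqref{H1} and \eqref{H2}. Then every $u\in\cL_0$ satisfies $(INV)$ and the divergence identities \eqref{divid}, and $u^{-1}\in W^{1,1}(b(\Omega),\R^3)$. If $u_k\in\cL_0$, $\sup_kE(u_k)<\infty$ and $u_k\rightharpoonup u$ in $W^{1,2}(\Omega,\R^3)$, then $u\in\cL_0$ and
$$
E(u)\le\liminf_{k\to\infty}E(u_k).
$$
Hence $E$ attains its minimum on $\cL_0$ whenever $\cL_0\ne\emptyset$.
\end{thm}

Thus $\cL_0$ is a part of the regular class of \cite{BHMCR2}. It contains every homeomorphism of finite energy with the Lusin $(N)$ condition, and it has no Lavrentiev gap of the kind found there.

To allow for cavitation we use the energy of \cite{MS} and \cite{CDL},
$$
E_c(u):=E(u)+\lambda P(\im(u,\Omega)),\qquad\lambda>0,
$$
where $P$ is the perimeter and $\im(u,\Omega)$ is the geometric image of the body.

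\begin{thm}\label{maincav}
Let $H$ satisfy \eqref{H1} and \eqref{H2}. Then every $u\in\cL$ satisfies $(INV)$. If $u_k\in\cL$, $\sup_kE_c(u_k)<\infty$ and $u_k\rightharpoonup u$ in $W^{1,2}(\Omega,\R^3)$, then $u\in\cL$ and
$$
E_c(u)\le\liminf_{k\to\infty}E_c(u_k).
$$
Hence $E_c$ attains its minimum on $\cL$ whenever it is finite at some $u\in\cL$.
\end{thm}

To our knowledge this is the first existence theorem for cavitation with $p=2$ in which the minimizer satisfies $(INV)$. The exponent in \eqref{H2} is the natural limit of the direct method. For every $a<2$ there are homeomorphisms with $\int(|Du_k|^2+J_{u_k}^{-a})$ bounded whose weak limit violates $(INV)$, see \cite[Theorem 1.2]{DHM}. In Theorem \ref{nematic} we also obtain minimizers for the neo-classical energy of nematic elastomers.

It is easy to see that preservation of links survives weak convergence. The main difficulty is to show that this condition on curves controls the images of spheres. This is the content of our last theorem, which concerns a single mapping.

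\begin{thm}\label{key}
Let $u$ be a deformation which is bounded on $\Omega$ and preserves links. Assume that
\begin{enumerate}[(a)]
\item $|u^{-1}(N)|=0$ whenever $|N|=0$,
\item there is $\Lambda<\infty$ such that
$$
\int_\Omega\chi(u)|Du|\,dx\le\Lambda\|\chi\|_{L^3(\R^3)}\quad\text{for every nonnegative }\chi\in C_c(\R^3).
$$
\end{enumerate}
Then for every $a\in\R^3$ and a.e.\ $r>0$ we have
\begin{equation}\label{strongINV}
\deg\bigl(u,S(a,r),u(x)\bigr)=\chi_{B(a,r)}(x)\quad\text{for a.e. }x\in\R^3.
\end{equation}
Moreover, $u$ is injective a.e.\ and $J_u>0$ a.e.
\end{thm}

In the proof we cut the sphere into small cells. Preservation of links allows us to split the difference of the two sides of \eqref{strongINV} into integer-valued functions, one for each cell. These can jump only on the cell or where $u$ passes through a small ball, and the isoperimetric inequality shows that their supports have small total measure. A cut-off near a small ball combined with the isoperimetric inequality was used in \cite{DHM} for a sequence of homeomorphisms. Here there is no such sequence, and the splitting takes its place. The $L^{3/2}$ estimate in Step 3 is modelled on the bound for crossing numbers of Freedman and He \cite{FH}.

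Let us also say what is not proved. We do not claim that every $(INV)$ mapping preserves links, so we obtain nothing about the minimum over the whole class of \cite{CDL} or the whole regular class of \cite{BHMCR2}. Logarithmic $H$ and traction boundary conditions are not covered.

\section{Preliminaries}

By $B(a,r)$ and $S(a,r)$ we denote the ball and the sphere. If $B$ is a ball, then $tB$ is the concentric ball with $t$ times its radius. Sobolev mappings and their derivatives are represented by Borel functions. The Hardy--Littlewood maximal operator is denoted by $M$. We use that $M$ is bounded on $L^{3/2}(\R^3)$ and that convolution with $|y|^{-2}$ maps $L^{3/2}(\R^3)$ to $L^3(\R^3)$, see \cite{St}.

\subsection{Area formula}

For $u\in W^{1,1}_{\loc}(\R^3,\R^3)$ there is a set $G_u$ of full measure which is a countable union of compact sets on which $u$ is Lipschitz. We set $\im(u,A):=u(A\cap G_u)$. For measurable $A$ and Borel $\chi\ge0$ we have (see \cite{Ha})
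\begin{equation}\label{area}
\int_A\chi(u)|J_u|\,dx=\int_{\R^3}\chi(y)\,\#\bigl(A\cap G_u\cap u^{-1}(y)\bigr)\,dy .
\end{equation}
It follows that condition (a) of Theorem \ref{key} holds if and only if $J_u\neq0$ a.e. It also follows that an a.e.\ injective deformation with $J_u>0$ a.e.\ maps almost all of $\Omega$ into $b(\Omega)$, so it is bounded on $\Omega$. For such a deformation H\"older's inequality and \eqref{area} give
\begin{equation}\label{holder}
\int_\Omega\chi(u)|Du|\,dx\le\|\chi\|_{L^3}\Bigl(\int_\Omega|Du|^{3/2}J_u^{-1/2}\,dx\Bigr)^{2/3}.
\end{equation}
By Young's inequality and \eqref{H2},
\begin{equation}\label{young}
\int_\Omega|Du|^{3/2}J_u^{-1/2}\,dx\le\int_\Omega\bigl(|Du|^2+J_u^{-2}\bigr)\,dx\le C\bigl(1+E(u)\bigr).
\end{equation}
Hence every $u\in\cL$ satisfies the assumptions of Theorem \ref{key}.

\subsection{Sobolev mappings on curves}

Curves are nonconstant, rectifiable and parametrized by arc length. Following Fuglede \cite{F}, for $u\in W^{1,p}_{\loc}$ we choose smooth mappings $u^m$ such that
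$$
g_u:=|Du|^p+\sum_m\bigl(|u^m-u|^p+|Du^m-Du|^p\bigr)\in L^1_{\loc}.
$$
If $\int_\gamma g_u<\infty$, then $u^m\circ\gamma$ converge uniformly to an absolutely continuous curve with speed at most $|Du|\circ\gamma$. This curve agrees with $u$ at all points of $\gamma$ where $g_u$ is finite, and we denote it by $u\circ\gamma$. Similarly, if $S$ is a sphere with $\int_Sg_u\,d\haus^2<\infty$, then $u^m\to u$ in $W^{1,p}(S)$.

In Definition \ref{deflink} it is understood that $g\ge g_u$. Since $g$ may be infinite on any null set, the definition does not depend on the representative of $u$.

\subsection{Linking number}

Let $\Sigma$ be a singular $2$-chain in $\R^3$. Let $\sigma$ be a continuous path which misses $\partial\Sigma$ and whose endpoints lie off $\Sigma$. Then the intersection number $\sigma\cdot\Sigma\in\mathbb Z$ is defined, see \cite[Chapter X]{ST}. It is additive in both arguments and vanishes if $\sigma$ misses $\Sigma$. It is unchanged by small uniform perturbations of $\sigma$ and by sense-preserving embeddings of an open set containing $\sigma$ and $\Sigma$. With a suitable choice of signs,
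\begin{align}
\sigma\cdot\Sigma&=\lk(\sigma,\partial\Sigma)&&\text{if $\sigma$ is closed},\label{int1}\\
\sigma\cdot\Sigma&=\deg(\Sigma,y)-\deg(\Sigma,y')&&\text{if $\Sigma$ is closed and $\sigma$ goes from $y$ to $y'$}.\label{int2}
\end{align}

\subsection{(INV) condition}

Let $S$ be an oriented surface which is bi-Lipschitz equivalent to a sphere, and let $f\in W^{1,2}(S,\R^3)$ be bounded. By smooth approximation (see \cite[Section 3]{CDL}) there is a unique integer-valued function $\deg(f,S,\cdot)\in BV(\R^3)$ such that
\begin{equation}\label{degree}
\int_{\R^3}\deg(f,S,y)\dive\xi(y)\,dy=\int_S\xi(f)\cdot(\partial_1f\times\partial_2f)\,d\haus^2
\end{equation}
for all $\xi\in C_c^\infty(\R^3,\R^3)$. Here $\partial_1,\partial_2$ refer to a positively oriented orthonormal tangent frame. This function vanishes outside any closed ball containing the values of $f$. If $f$ is continuous, it agrees with the Brouwer degree a.e.\ off $f(S)$. Its total variation is at most the area of $f$, so the Sobolev inequality in $BV$ gives
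\begin{equation}\label{iso}
|\{\deg(f,S,\cdot)\ne0\}|\le C\Bigl(\int_S|\partial_1f\times\partial_2f|\,d\haus^2\Bigr)^{3/2}.
\end{equation}

\begin{definition}[\cite{CDL}]
A deformation $u$, bounded on $\Omega$ and with $J_u\neq0$ a.e., satisfies $(INV)$ if for every $a$ and a.e.\ $r>0$ the function $x\mapsto\deg(u,S(a,r),u(x))$ is nonzero a.e.\ in $B(a,r)$ and zero a.e.\ outside $B(a,r)$.
\end{definition}

Clearly \eqref{strongINV} implies $(INV)$. The absence of cavitation is expressed by the \emph{divergence identities} (see \cite{HMC}),
\begin{equation}\label{divid}
\int_{\R^3}\bigl(\xi(u)\cdot\cof Du\,\nabla\phi+\phi\,(\dive\xi)(u)\,J_u\bigr)\,dx=0
\end{equation}
for all $\phi\in C_c^\infty(\R^3)$ and $\xi\in C_c^\infty(\R^3,\R^3)$.

\section{Mappings that preserve links}

We begin with the basic examples and with stability under weak convergence.

\begin{lemma}\label{examples}
Let $F\subseteq\Omega$ be finite, possibly empty. Let $u\in W^{1,p}_{\loc}(\R^3,\R^3)$ be equal to $b$ outside $\Omega$ and be a homeomorphism of $\R^3\setminus F$ onto its image. Then $u$ preserves links.
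\end{lemma}

\begin{proof}
Take $g(x)=g_u(x)+\sum_{a\in F}|x-a|^{-1}$. A loop on which $g$ is integrable misses $F$, so it bounds a $2$-chain in $\R^3\setminus F$. The embedding $u$ is sense-preserving because $b$ is. Hence it keeps intersection numbers, and \eqref{int1} gives the claim.
\end{proof}

\begin{lemma}\label{closed}
Let $p>1$. Let $u_k\in W^{1,p}_{\loc}(\R^3,\R^3)$ preserve links and be equal to $b$ outside $\Omega$. If $u_k\rightharpoonup u$ in $W^{1,p}(\Omega,\R^3)$ and $u=b$ outside $\Omega$, then $u$ preserves links.
\end{lemma}

\begin{proof}
Passing to a subsequence we may assume that $\sum_k\|u_k-u\|_{L^1}<\infty$. Fix $1<q<p$. The functions $f_k:=|Du_k|^q\chi_\Omega$ are bounded in $L^{p/q}$. By Mazur's lemma there are convex combinations $F_m$ of $\{f_k:k\ge m\}$ which converge in $L^{p/q}$ so fast that $\sup_mF_m\in L^1$. Let $g_k$ be the function from Definition \ref{deflink} for $u_k$. For sufficiently small $\varepsilon_k>0$ the function
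$$
g:=g_u+\sum_k\varepsilon_kg_k+\sum_k|u_k-u|+\sup_mF_m
$$
is locally integrable.

Let $\gamma_1,\gamma_2$ be disjoint loops on which $g$ is integrable, and let $u\circ\gamma_1$ and $u\circ\gamma_2$ be disjoint. For each $m$ there is $k\ge m$ with
$$
\int_{\gamma_1}f_k+\int_{\gamma_2}f_k\le\int_{\gamma_1}F_m+\int_{\gamma_2}F_m\le\int_{\gamma_1}g+\int_{\gamma_2}g.
$$
Outside $\Omega$ the derivatives $Du_k=Db$ are bounded. Hence, along a subsequence, both $u_k\circ\gamma_i$ are bounded in $W^{1,q}$. They converge to $u\circ\gamma_i$ in $L^1$, and therefore uniformly. For large $k$ in this subsequence they are disjoint and
\[
\lk(u\circ\gamma_1,u\circ\gamma_2)=\lk(u_k\circ\gamma_1,u_k\circ\gamma_2)=\lk(\gamma_1,\gamma_2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
\step{1}{Choose a good sphere}

By (b), and since $b$ is bi-Lipschitz, there is $j\in L^{3/2}_{\loc}(\R^3)$ such that
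\begin{equation}\label{flux}
\int_{\R^3}\chi(u)|Du|\,dx=\int_{\R^3}\chi\,j\,dy\quad\text{for all Borel }\chi\ge0.
\end{equation}
Fix $a\in\R^3$ and $R>0$. After changing $u$ on a null set we find a closed ball $K$ which contains $u(x)$ for all $x\in\Omega\cup B(a,R)$. Let $K'$ be the concentric closed ball whose radius is larger by one. The measure $A\mapsto|u^{-1}(A)|$ is finite on $K'$ and absolutely continuous by (a). Thus
\begin{equation}\label{small}
|u^{-1}(A)|\to0\quad\text{as }|A|\to0,\ A\subseteq K'.
\end{equation}

We put $j_0:=j\chi_{K'}\in L^{3/2}$ and $I:=j_0*|\cdot|^{-2}\in L^3$. By \eqref{flux} the function $I(u)|Du|$ is locally integrable. Let $g$ be the sum of this function, of $g_u$ (with $p=2$) and of the function from Definition \ref{deflink}. For a.e.\ $r<R$ the sphere $S:=S(a,r)$ satisfies $\int_Sg\,d\haus^2<\infty$. We fix such an $r$, write $B:=B(a,r)$ and prove \eqref{strongINV}. The constants below may depend on $u$ and $S$, but not on the parameters $h$ and $\eta$.

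\step{2}{Replace $u$ on $S$ by a union of small cones}

Let $h=1/k$ with $k\in\mathbb N$. Divide each face of a cube centered at $a$ into $k^2$ equal squares, project them radially to $S$ and apply a rotation about $a$. We obtain closed cells $D_1,\dots,D_{6k^2}$, each uniformly bi-Lipschitz equivalent to a square of side $h$. The union $T$ of their boundaries is connected.

For Borel $f\ge0$ the average of $h\int_Tf\,d\haus^1$ over all rotations is at most $C\int_Sf\,d\haus^2$. We can therefore choose the rotation so that $\int_Tg\,d\haus^1<\infty$ and
$$
h\int_T|Du|^2\,d\haus^1\le C,\qquad
h\int_{T\cap\{|Du|^2>1/h\}}|Du|^2\,d\haus^1\le C\int_{S\cap\{|Du|^2>1/h\}}|Du|^2\,d\haus^2.
$$
The last integral tends to zero with $h$. The numbers $\ell_i:=h+\int_{\partial D_i}|Du|\,d\haus^1$ satisfy $\ell_i^2\le Ch^2+Ch\int_{\partial D_i}|Du|^2\,d\haus^1$. It follows that
\begin{equation}\label{ell}
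\sum_i\ell_i^2\le C\qquad\text{and}\qquad\max_i\ell_i\to0\text{ as }h\to0.
\end{equation}

From now on $u$ on $T$ means the continuous limit of $u^m$. Choose $y_i\in u(\partial D_i)$. Define $\tu\colon S\to K$ so that on $D_i$ it is the cone over $u|_{\partial D_i}$ with vertex $y_i$. Then $\tu$ is continuous, $\tu\in W^{1,2}(S)$ and $|\tu(S)|=0$. The cone $\tu|_{D_i}$ has area at most $\ell_i^2$ and lies in the closed ball $B_i$ with center $y_i$ and radius $\ell_i$.

The mappings $u$ and $\tu$ have the same trace on $\partial D_i$. Together they form a $W^{1,2}$ mapping on two copies of $D_i$ glued along the boundary. Let $d_i$ be its degree. By \eqref{degree} we have $\deg(u,S,\cdot)-\deg(\tu,S,\cdot)=\sum_id_i$. Hence \eqref{iso} and \eqref{ell} give
\begin{equation}\label{degclose}
\bigl|\{\deg(u,S,\cdot)\ne\deg(\tu,S,\cdot)\}\bigr|\le C\sum_i\Bigl(\int_{D_i}|Du|^2\,d\haus^2+\ell_i^2\Bigr)^{3/2}\xrightarrow{h\to0}0.
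\end{equation}

\step{3}{Show that the image of almost every segment misses $u(T)$}

The set $\Gamma:=u(T)$ is compact, connected and of finite length, and
$$
\int_\Gamma I\,d\haus^1\le\int_TI(u)|Du|\,d\haus^1<\infty .
$$
Let $\Gamma_\delta$ be its open $\delta$-neighborhood, $0<\delta<1$. We claim that
\begin{equation}\label{noflux}
\frac1\delta\int_{\Gamma_\delta}j\,dy\to0\quad\text{as }\delta\to0.
\end{equation}
If $\Gamma$ is a point, this follows from H\"older's inequality. Otherwise let $2\delta<\diam\Gamma$. By connectedness, $\haus^1(\Gamma\cap B(y,2\delta))\ge\delta$ for every $y\in\Gamma_\delta$. Therefore
$$
\frac1\delta\int_{\Gamma_\delta}j\,dy\le\frac1{\delta^2}\int_\Gamma\int_{B(\zeta,2\delta)}j_0\,dy\,d\haus^1(\zeta)
\le4\int_\Gamma\int_{B(\zeta,2\delta)}\frac{j_0(y)}{|y-\zeta|^2}\,dy\,d\haus^1(\zeta).
$$
The inner integral on the right is at most $I(\zeta)$, so \eqref{noflux} follows by dominated convergence.

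Fix $z\in\R^3\setminus\{0\}$. For a.e.\ $x$ the function $g$ is integrable on $[x,x+z]$ and finite at the endpoints. If the image of this segment meets $\Gamma$ and $u(x)\notin\Gamma_\delta$, then
$$
\int_{[x,x+z]}\chi_{\Gamma_\delta}(u)|Du|\,d\haus^1\ge\delta.
$$
We integrate in $x$ and use \eqref{flux}. The set of $x$ for which the image of $[x,x+z]$ meets $\Gamma$ thus has measure at most
$$
|u^{-1}(\Gamma_\delta)|+\frac{|z|}{\delta}\int_{\Gamma_\delta}j\,dy.
$$
This tends to zero with $\delta$ by \eqref{small} and \eqref{noflux}.

\step{4}{Split the defect into contributions of the cells}

By Step 3 and (a), for a.e.\ pair $(x,x')$ all of the following hold:
\begin{itemize}
\item $g$ is integrable on $[x,x']$ and finite at $x$ and $x'$,
\item $[x,x']$ misses $T$ and its image misses $u(T)$,
\item $x,x'\notin S$ and $u(x),u(x')\notin\tu(S)$.
\end{itemize}
For such pairs we define the integers
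$$
n_i(x,x'):=\bigl(u\circ[x,x']\bigr)\cdot\tu|_{D_i}-[x,x']\cdot D_i .
$$
They are antisymmetric in $(x,x')$. They are also measurable, since we may compute them with $u^m$ in place of $u$ for large $m$.

For a.e.\ triple $(x,x',x'')$ we apply Definition \ref{deflink} to $\partial D_i$ and to the triangular loop with these vertices. Their images are disjoint, so \eqref{int1} yields
$$
n_i(x,x')+n_i(x',x'')+n_i(x'',x)=0.
$$
By Fubini's theorem we can fix $x''$ so that this holds for a.e.\ $(x,x')$. Then $w_i:=n_i(\cdot,x'')$ is a measurable integer-valued function with
\begin{equation}\label{primitive}
n_i(x,x')=w_i(x)-w_i(x')\quad\text{for a.e. }(x,x').
\end{equation}

Let $U$ be a closed ball containing $\overline\Omega$, $S$ and $b^{-1}(K')$. If $[x,x']$ misses $U$, then $n_i(x,x')=0$. Since $\R^3\setminus U$ is connected, $w_i$ is a.e.\ constant there. We subtract this constant and so assume that $w_i=0$ a.e.\ outside $U$.

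Now we sum \eqref{primitive} over $i$ and use \eqref{int2} for the closed surfaces $\tu$ and $S$. We find that the two sides of
\begin{equation}\label{split}
\deg\bigl(\tu,S,u(x)\bigr)-\chi_B(x)=\sum_iw_i(x)
\end{equation}
differ by a constant for a.e.\ $x$. Both vanish outside $U$, so \eqref{split} holds a.e.

\step{5}{Estimate the set where the defect does not vanish}

By the Vitali covering lemma we select pairwise disjoint balls $B_\alpha$ among the balls $B_i$, and we assign to each $i$ one selected index $\alpha$ with $B_i\subseteq3B_\alpha$. Fix $\eta\in(0,1)$. Let $h$ be so small that every cell has area at most $\eta$ and $4\max_i\ell_i\le1$. We divide the indices assigned to a given $\alpha$ into at most $C/\eta$ groups $Q$, so that each set $D_Q:=\bigcup_{i\in Q}D_i$ has area at most $2\eta$.

Fix one such group $Q$, belonging to $\alpha$, and set
$$
Z_Q:=\Bigl\{\sum_{i\in Q}w_i\ne0\Bigr\},\qquad
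\psi(y):=\min\Bigl\{1,\frac{\dist(y,3B_\alpha)}{\ell_\alpha}\Bigr\},\qquad
f:=\chi_{Z_Q}\,\psi(u).
$$
Then $0\le f\le1$ and $f=0$ a.e.\ outside $U$. We claim that for a.e.\ $(x,x')$
\begin{equation}\label{upper}
|f(x)-f(x')|\le\frac1{\ell_\alpha}\int_{[x,x']}\chi_{4B_\alpha}(u)|Du|\,d\haus^1+\#\bigl([x,x']\cap D_Q\bigr).
\end{equation}
The first term on the right bounds the variation of $\psi(u)$ along the segment. So \eqref{upper} is clear if both endpoints lie in $Z_Q$ or both lie outside $Z_Q$. It is also clear if the segment meets $D_Q$.

In the remaining case \eqref{primitive} gives $\sum_{i\in Q}n_i(x,x')\neq0$, although the segment misses $D_Q$. Its image must therefore meet one of the cones $\tu(D_i)\subseteq3B_\alpha$, $i\in Q$. Hence $\psi(u)$ vanishes somewhere on the segment. The left-hand side of \eqref{upper} is the value of $\psi(u)$ at one endpoint, and the claim follows.

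We put $x'=x+z$ in \eqref{upper} and integrate in $x$. With the help of \eqref{flux} we obtain, for a.e.\ $z$,
$$
\int_{\R^3}|f(x+z)-f(x)|\,dx\le|z|\Bigl(\frac1{\ell_\alpha}\int_{4B_\alpha}j_0\,dy+\haus^2(D_Q)\Bigr).
$$
Thus $f\in BV(\R^3)$ and its variation is at most a constant multiple of the bracket. Moreover,
$$
\Bigl(\frac1{\ell_\alpha}\int_{4B_\alpha}j_0\,dy\Bigr)^{3/2}\le C\ell_\alpha^3\inf_{B_\alpha}(Mj_0)^{3/2}\le C\int_{B_\alpha}(Mj_0)^{3/2}\,dy.
$$
Since $f=1$ on $Z_Q\setminus u^{-1}(4B_\alpha)$, the Sobolev inequality gives
$$
\bigl|Z_Q\setminus u^{-1}(4B_\alpha)\bigr|\le C\int_{B_\alpha}(Mj_0)^{3/2}\,dy+C\eta^{1/2}\haus^2(D_Q).
$$

Let $V_h:=\bigcup_\alpha4B_\alpha\subseteq K'$. We sum over all groups and use \eqref{split} and the disjointness of the balls $B_\alpha$. This yields
$$
\bigl|\{x:\deg(\tu,S,u(x))\ne\chi_B(x)\}\bigr|\le|u^{-1}(V_h)|+\frac C\eta\int_{V_h}(Mj_0)^{3/2}\,dy+C\eta^{1/2}.
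$$
By \eqref{ell} we have $|V_h|\le C\sum_i\ell_i^3\to0$. Hence the first two terms on the right tend to zero with $h$, by \eqref{small} and because $Mj_0\in L^{3/2}$. Together with \eqref{degclose} and \eqref{small} this shows that
$$
\bigl|\{x:\deg(u,S,u(x))\ne\chi_B(x)\}\bigr|\le C\eta^{1/2}.
$$
As $\eta$ and $R$ were arbitrary, \eqref{strongINV} is proved.

\step{6}{Prove that $u$ is injective a.e.\ and that $J_u>0$ a.e}

Take a countable family of balls which satisfy \eqref{strongINV} and separate the points of $\R^3$. Outside a null set, the value $u(x)$ determines which of these balls contain $x$. Hence $u$ is injective a.e.

Let $\phi(x)=\rho(|x-a|)$ be a smooth radial function with compact support. We define $\Phi\in L^1(\R^3)$ by
$$
\Phi:=-\int_0^\infty\rho'(r)\deg(u,S(a,r),\cdot)\,dr.
$$
Integrating \eqref{strongINV} and \eqref{degree} in $r$ we obtain
\begin{equation}\label{Phi}
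\Phi\circ u=\phi\ \text{ a.e.}\qquad\text{and}\qquad
\int_{\R^3}\Phi\dive\xi\,dy=-\int_{\R^3}\xi(u)\cdot\cof Du\,\nabla\phi\,dx
\end{equation}
for all $\xi\in C_c^\infty(\R^3,\R^3)$. We know that $u$ is injective a.e.\ and that $J_u\ne0$ a.e. So the second identity and \eqref{area} imply that $\Phi\in W^{1,1}(\R^3)$ and
$$
\nabla\Phi(u)=\frac{\cof Du\,\nabla\phi}{|J_u|}=\sgn J_u\,(Du)^{-T}\nabla\phi\quad\text{a.e.}
$$

Almost all of $\R^3$ is covered by countably many sets on each of which $\Phi$ and $\nabla\Phi$ agree with a $C^1$ function and its gradient. By (a) the preimages of these sets cover almost all of $\R^3$. We may therefore differentiate $\Phi\circ u=\phi$ a.e.\ by the chain rule, and we get
$$
\nabla\phi=(Du)^T\nabla\Phi(u)=\sgn J_u\,\nabla\phi .
$$
Since $\phi$ was an arbitrary radial test function, $J_u>0$ a.e.
\end{proof}

As a by-product we can weaken the assumptions of the three-dimensional result of \cite{DHM} for fixed boundary values. The sequence need not be bounded in $W^{1,2}$, and the condition on the Jacobian is needed only for the limit.

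\begin{corollary}
Let $p>1$ and let $u_k\in W^{1,p}_{\loc}(\R^3,\R^3)$ be homeomorphisms equal to $b$ outside $\Omega$. Assume that they converge weakly in $W^{1,p}(\Omega,\R^3)$ to a deformation $u$ with $J_u>0$ a.e.\ and $|Du|^{3/2}J_u^{-1/2}\in L^1(\Omega)$. Then $u$ satisfies $(INV)$.
\end{corollary}

\begin{proof}
By \cite[Theorem 1.1]{BHZ}, a weak $W^{1,p}$ limit of homeomorphisms in $\R^3$ with positive Jacobian a.e.\ is injective a.e. Hence (a) and (b) follow from \eqref{area} and \eqref{holder}. Lemmas \ref{examples} and \ref{closed} show that $u$ preserves links, and Theorem \ref{key} applies.
\end{proof}

\section{Existence of minimizers}

\subsection{Convergence of Jacobians}

Here we follow \cite{CDH} and identify the limit of the Jacobians through the measure of images. A similar argument for $|J_u|$ appears in \cite{BHMCR}.

\begin{thm}\label{compact}
Let $H$ satisfy \eqref{H1} and \eqref{H2}. Let $u_k\in\cL$ satisfy $\sup_kE(u_k)<\infty$ and $u_k\rightharpoonup u$ in $W^{1,2}(\Omega,\R^3)$. Assume that $\chi_{\im(u_k,\Omega)}\to\chi_V$ in $L^1(\R^3)$ for some Borel set $V$. Then $u\in\cL$, $J_{u_k}\rightharpoonup J_u$ in $L^1(\Omega)$, $\im(u,\Omega)=V$ up to a null set and
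$$
E(u)\le\liminf_{k\to\infty}E(u_k).
$$
\end{thm}

\begin{proof}
Extended by $b$, the limit $u$ is a deformation which is bounded on $\Omega$. It preserves links by Lemma \ref{closed}. By \eqref{H1} the Jacobians $J_{u_k}$ are equiintegrable. So every subsequence has a further subsequence along which $u_k\to u$ a.e.\ and $J_{u_k}\rightharpoonup\theta$ in $L^1(\Omega)$. Since $H$ is convex and lower semicontinuous, $\int_\Omega H(\theta)<\infty$, and hence $\theta>0$ a.e.

For $\chi\in C_c(\R^3)$ the area formula gives
$$
\int_\Omega\chi(u_k)J_{u_k}\,dx=\int_{\im(u_k,\Omega)}\chi\,dy.
$$
The functions $\chi(u_k)$ converge boundedly a.e., so we can pass to the limit and obtain
\begin{equation}\label{push}
\int_\Omega\chi(u)\,\theta\,dx=\int_V\chi\,dy .
\end{equation}
This identity extends to all bounded Borel $\chi$. As $\theta>0$, it implies condition (a) of Theorem \ref{key}.

For nonnegative $\chi\in C_c(\R^3)$ we have $\chi(u_k)Du_k\rightharpoonup\chi(u)Du$ in $L^2(\Omega)$. Thus \eqref{holder} and \eqref{young}, applied to $u_k$, give
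$$
\int_\Omega\chi(u)|Du|\,dx\le\liminf_{k\to\infty}\int_\Omega\chi(u_k)|Du_k|\,dx\le C\|\chi\|_{L^3},
$$
which is condition (b). By Theorem \ref{key}, $u$ is injective a.e.\ and $J_u>0$ a.e.

Let $G\subseteq\Omega\cap G_u$ be a set of full measure in $\Omega$ on which $u$ is injective. By \eqref{push} we have $u(x)\in V$ for a.e.\ $x\in\Omega$, so we may assume that $u(G)\subseteq V$. Let $A\subseteq G$ be a compact set on which $u$ is continuous. We use \eqref{push} with $\chi=\chi_{u(A)}$ and then \eqref{area} to get
$$
\int_A\theta\,dx=|u(A)|=\int_AJ_u\,dx .
$$
Hence $\theta=J_u$ a.e. In particular the whole sequence $J_{u_k}$ converges weakly to $J_u$. Now \eqref{push} with $\chi=1$ gives $|V|=|\im(u,\Omega)|$, so these sets agree up to a null set. The inequality for $E$ follows from the convexity of both terms in \eqref{energy}, and it shows that $u\in\cL$.
\end{proof}

\subsection{Model without cavitation}

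\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in\cL_0$. It satisfies the assumptions of Theorem \ref{key} by \eqref{holder} and \eqref{young}, so it satisfies $(INV)$. By \eqref{area} we have $\im(u,\Omega)=b(\Omega)$ up to a null set, so $u$ covers almost all of $\R^3$ exactly once. For radial $\phi$ and the function $\Phi$ from \eqref{Phi} it follows that
$$
\int_{\R^3}\Phi\dive\xi\,dy=\int_{\R^3}\phi\,(\dive\xi)(u)\,J_u\,dx .
$$
Together with \eqref{Phi} this is \eqref{divid} for radial $\phi$ with an arbitrary center. A mollification of a general $\phi\in C_c^\infty(\R^3)$ is a superposition of such functions, so \eqref{divid} holds for all $\phi$.

Given $\xi$, choose $\phi$ with $\phi(x)=x_i$ on a sufficiently large ball. Then \eqref{divid} reads
$$
\int_{\R^3}(u^{-1})_i\dive\xi\,dy=-\int_{\R^3}\xi(u)\cdot\cof Du\,e_i\,dx=-\int_{\R^3}\xi\cdot\bigl((Du)^{-T}e_i\bigr)\circ u^{-1}\,dy .
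$$
As $\cof Du\in L^1_{\loc}$, we obtain that $u^{-1}\in W^{1,1}_{\loc}(\R^3,\R^3)$.

For a sequence in $\cL_0$ all the sets $\im(u_k,\Omega)$ equal $b(\Omega)$ up to null sets. Theorem \ref{compact} with $V=b(\Omega)$ shows that $u\in\cL_0$ and gives the lower semicontinuity. A minimizing sequence is bounded in $W^{1,2}(\Omega,\R^3)$, so a subsequence converges weakly to a minimizer.
\end{proof}

\subsection{Model that allows for cavitation}

\begin{proof}[Proof of Theorem \ref{maincav}]
Every $u\in\cL$ satisfies $(INV)$ by \eqref{holder}, \eqref{young} and Theorem \ref{key}. Given $u_k$, we pass to a subsequence along which $E_c(u_k)$ converges to the lower limit. The sets $\im(u_k,\Omega)$ lie in $b(\Omega)$ up to null sets and have bounded perimeters. By the compactness and lower semicontinuity theorems for sets of finite perimeter \cite[Proposition 3.38 and Theorem 3.39]{AFP}, a further subsequence converges in measure to a set $V$ with
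$$
P(V)\le\liminf_{k\to\infty}P(\im(u_k,\Omega)).
$$
By Theorem \ref{compact} we have $u\in\cL$, $V=\im(u,\Omega)$ up to a null set and $E(u)\le\liminf_kE(u_k)$. Adding the two inequalities gives the lower semicontinuity of $E_c$. The existence of a minimizer follows as before.
\end{proof}

\begin{remark}
By Lemma \ref{examples} and Theorem \ref{maincav}, every weak limit of homeomorphisms with finitely many cavities and with bounded $E_c$ belongs to $\cL$. In particular it satisfies $(INV)$.
\end{remark}

\subsection{Nematic elastomers}

A nematic elastomer carries a director field $m$ with values in $\mathbb S^2$, defined on the deformed body. Given a continuous function $A\colon\mathbb S^2\to GL(3)$ we consider
$$
E_n(u,m):=\int_\Omega\bigl(|A(m\circ u)Du|^2+H(J_u)\bigr)\,dx+\int_{b(\Omega)}|Dm|^2\,dy .
$$
The neo-classical energy of Bladon, Terentjev and Warner \cite{BTW}, with a Frank term, is obtained for the incompressible $H$ and
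$$
A(m)=\beta^{-1}m\otimes m+\beta^{1/2}(\mathrm{Id}-m\otimes m),\qquad\beta>0 .
$$
The existence theorems in \cite{BD}, \cite{BHMC} and \cite{HS} require faster than quadratic growth in $Du$. For a clamped body we can now treat the original energy.

\begin{thm}\label{nematic}
Let $H$ satisfy \eqref{H1} and \eqref{H2} and let $\cL_0\ne\emptyset$. Then $E_n$ attains its minimum on $\cL_0\times W^{1,2}(b(\Omega),\mathbb S^2)$.
\end{thm}

\begin{proof}
Let $(u_k,m_k)$ be a minimizing sequence. Then $E(u_k)$ is bounded. By Theorems \ref{main} and \ref{compact} we may assume that $u_k\rightharpoonup u\in\cL_0$ in $W^{1,2}$, $u_k\to u$ a.e.\ and $J_{u_k}\rightharpoonup J_u$ in $L^1$. We may also assume that $m_k\to m$ weakly in $W^{1,2}$ and a.e.

For Borel $Z\subseteq b(\Omega)$, H\"older's inequality, \eqref{area} and \eqref{young} give
$$
|u_k^{-1}(Z)|\le|Z|^{2/3}\Bigl(\int_\Omega J_{u_k}^{-2}\,dx\Bigr)^{1/3}\le C|Z|^{2/3},
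$$
and the same holds for $u$. By the theorems of Egorov and Lusin, outside a set $Z$ of arbitrarily small measure $m$ is uniformly continuous and $m_k\to m$ uniformly. It follows that $m_k\circ u_k\to m\circ u$ in measure. Hence $A(m_k\circ u_k)Du_k\rightharpoonup A(m\circ u)Du$ in $L^2(\Omega)$, and all three terms of $E_n$ are lower semicontinuous along our sequence.
\end{proof}

\end{document}
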